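\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, enumerate, hyperref}

\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{mainthm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\rcd}{\mathrm{RCD}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ad}{Ad}

\title[The fibration theorem for Alexandrov spaces]{The fibration theorem for Alexandrov spaces and small spaces of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an Alexandrov space sufficiently close to a closed Riemannian manifold, or more generally to an Alexandrov space with uniformly weak singularities, is a locally trivial fiber bundle over it. This is the fibration theorem conjectured by Yamaguchi in 1996.

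As an application, let $X$ be an $\rcd(-\varepsilon,N)$ space with $\diam(X)\leq 1$ and Alexandrov curvature $\geq-\kappa$, where $\varepsilon=\varepsilon(\kappa,N)$. We show that every torsion-free quotient of $\pi_1(X)$ is induced by a fibration of $X$ over an infranilmanifold.
\end{abstract}

\maketitle

\section{Introduction}

The fibration theorem of Yamaguchi \cite{yam91} states that if closed Riemannian $n$-manifolds $X_i$ and a closed Riemannian manifold $Y$ satisfy
\[ \sec(X_i)\geq -1, \hspace{3cm} d_{GH}(X_i,Y)\to 0, \]
then $X_i$ is a fiber bundle over $Y$ for $i$ large enough. It is the basic tool for studying collapse under a lower curvature bound. For example, an almost non-negatively curved manifold has a finite cover that fibers over a nilmanifold with simply connected fiber \cite{kpt}.

In the non-smooth setting, Zamora--Zhu \cite{zz} proved that an $\rcd(K,N)$ space $X$ of small diameter with $\rank(\pi_1(X))=N$ is homeomorphic to an infranilmanifold. Here the rank of a virtually polycyclic group is its Hirsch length. When the rank is smaller, one would like $X$ to fiber over an infranilmanifold of that dimension, at least up to a finite cover. A Ricci bound is not enough for this \cite{anderson}. Under a sectional bound in the sense of Alexandrov, what has been missing is the fibration theorem itself.

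In \cite{yam96}, Yamaguchi considered an Alexandrov space $X$ close to a $k$-dimensional Alexandrov space $Y$ all of whose points are $(k,\delta)$-strained. He constructed a Gromov--Hausdorff approximation $f:X\to Y$ that is an \emph{$\eta$-almost Lipschitz submersion} for a small $\eta$. This means that for $x\neq x'$,
\begin{equation}\label{eq:als}
 \left\vert \frac{d(f(x),f(x'))}{d(x,x')}-\sin\theta\right\vert\leq\eta ,
\end{equation}
where $\theta$ is the infimum of $\pi/2$ and the angles $\angle x'xx''$ with $x''\neq x$ in the fiber through $x$. He conjectured that, as in the smooth case, one actually gets a locally trivial fibration (see also \cite{fuj1, hhwz}). Our main result provides this fibration.

\begin{mainthm}\label{thm:fibration}
For each $k\in\mathbb{N}$, $\eta>0$, there is $\delta>0$ with the following property. Let $X$, $Y$ be Alexandrov spaces of curvature $\geq-1$ such that $\dim Y=k$ and every point of $Y$ has a $(k,\delta)$-strainer of length $\ell\in(0,1]$. Let $\varphi:X\to Y$ be an $\varepsilon$-Gromov--Hausdorff approximation with $0<\varepsilon\leq\delta^2\ell$. Then there is a locally trivial fibration $f:X\to Y$ at uniform distance $\leq\varepsilon/\delta$ from $\varphi$ that is also an $\eta$-almost Lipschitz submersion.
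\end{mainthm}

Nothing is assumed about the dimension or the singularities of $X$. Perelman obtained the long exact homotopy sequence that such a bundle would have \cite{per97}, and by the work of Rong--Xu and Xu--Yao, Yamaguchi's map is a Hurewicz fibration \cite{rong-xu, xu-yao}. The closest earlier result is due to Fujioka \cite{fuj1}, who proved local triviality when the volumes of the spaces of directions of $X$ have a lower bound that is large compared with $\delta$.

The proof of Theorem \ref{thm:fibration} is equivariant and does not need the fibers to be small. This lets us describe small spaces of any rank.

\begin{mainthm}\label{thm:infranil}
For each $\kappa\geq0$, $N\geq1$, there is $\varepsilon>0$ with the following property. Let $(X,d,\mm)$ be an $\rcd(-\varepsilon,N)$ space with $\diam(X)\leq1$ such that $(X,d)$ is an Alexandrov space of curvature $\geq-\kappa$. Then every surjective morphism from $\pi_1(X)$ to a torsion-free group $\Lambda$ is induced by a locally trivial fibration of $X$ over an infranilmanifold with fundamental group $\Lambda$.
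\end{mainthm}

\begin{corollary}\label{cor:ranks}
After decreasing $\varepsilon(\kappa,N)$, any $X$ as in Theorem \ref{thm:infranil} satisfies the following.
\begin{enumerate}[(i)]
\item $X$ fibers over a torus of dimension $b_1(X)$.
\item If $\pi_1(X)$ is torsion-free, then $X$ fibers over an infranilmanifold of dimension $\rank(\pi_1(X))$ with simply connected fiber.
\item A cover of $X$ of degree $\leq C(N)$ fibers over a nilmanifold of dimension $\rank(\pi_1(X))$, and the fiber is connected with finite fundamental group.
\end{enumerate}
\end{corollary}

After re-scaling, these results apply to every $n$-dimensional Alexandrov space of curvature $\geq-1$ and diameter $\leq\varepsilon(n)$. For Riemannian manifolds, (i) is due to Huang--Huang--Wang--Zhu \cite{hhwz}, improving on \cite{yam91}. Wang \cite{wang} obtained fibrations as in (iii) for manifolds and $\rcd$ spaces under additional hypotheses. Theorem \ref{thm:infranil} allows arbitrary Alexandrov singularities and does not pass to a cover.

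\subsection{Strategy and Outline}

By a theorem of Perelman, the lift to $X$ of a distance chart of $Y$ is a locally trivial fibration. The difficulty is to glue these local fibrations. Deformation arguments require two maps to be close compared with the geometry of the fiber, and this geometry is not controlled. If one instead averages the charts, the fibers are cut out by linear combinations of distance functions. The coefficients have both signs and change from one fiber to the next, so Perelman's theorem does not apply on $X$.

We apply it on $X\times\R^m$. An equation $g^+-g^-=0$ is replaced by the two equations $g^++z=0$ and $g^-+z=0$ in a new variable $z$, and the coefficients themselves become further Euclidean coordinates. The resulting map can be arranged to be regular in Perelman's sense, so all nearby linear slices of $X$ are fibers of a single bundle (Lemma \ref{lem:slices}). Our map $f$ is locally a pullback of this bundle. The pullback only needs continuity in $y\in Y$, so the lack of smoothness of $Y$ is harmless.

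Section \ref{sec:discussion} discusses the limits of these results and disproves a conjecture from \cite{zz}. Section \ref{sec:prelims} collects the known theorems we use. Section \ref{sec:topology} contains the lemma on slices. Theorems \ref{thm:fibration} and \ref{thm:infranil} are proven in Sections \ref{sec:fibration} and \ref{sec:infranil}, respectively.

\section{Related problems and results}\label{sec:discussion}

\subsection{More singular bases} Our map comes from a variant of the constructions of Fukaya and Yamaguchi \cite{fukaya, yam96}. We do not claim that every almost Lipschitz submersion is a bundle. Our argument also does not decide whether Theorem \ref{thm:fibration} holds for all limits without proper extremal subsets, the setting of \cite{per97}. See \cite{fuj2} for a partial result in that direction.

\subsection{Collapsed $\rcd(K,N)$ spaces} By the examples of Anderson \cite{anderson}, the Alexandrov bound cannot be removed from Theorem \ref{thm:infranil} when the rank is $N-1$. It was conjectured in \cite[Section 2.1]{zz} that no such bound is needed when the gap between dimension and rank is small: for $\varepsilon=\varepsilon(K,n)$, an $\rcd(K,n+\varepsilon)$ space with diameter $\leq\varepsilon$ and fundamental group of rank $n$ should be an infranilmanifold. This fails for all $K<0$ and $n\geq3$. The mechanism, in which a weight opens up a cone, is the one used in \cite{hnw, rt, zhou}.

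\begin{proposition}
For each $n\geq3$, $\varepsilon>0$, there is an $\rcd(-1,n+\varepsilon)$ space of diameter $\leq\varepsilon$ homeomorphic to the complement of an open ball in the $n$-torus.
\end{proposition}

\begin{proof}
For small $a>0$, set $b:=\varepsilon a(1-a)/(n-1)$ and $c:=(1-b-\varepsilon a)^{1/2}$. Take a smooth $\beta:\R\to[0,1]$ that is positive exactly on $(-\infty,c)$, and let $h:[1,\infty)\to\R$ solve
\[ h''=b\,\beta(h')\,h/r^2,\qquad h(1)=1,\qquad h'(1)=0. \]
Then $0\leq h'<c$ and $h\leq r$. Also $h'\to c$, for otherwise $h''$ would be bounded below by a positive multiple of $1/r$. Equip $[1,\infty)\times\mathbb{S}^{n-1}$ with the metric $dr^2+h^2g_{\mathbb{S}^{n-1}}$ and the density $r^{\varepsilon a}$. The boundary is totally geodesic, and the eigenvalues of the $(n+\varepsilon)$-dimensional Bakry--\'Emery tensor are
\begin{gather*}
 \frac{\varepsilon a(1-a)}{r^2}-(n-1)\frac{h''}{h}\geq0,\\
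 (n-2)\frac{1-(h')^2}{h^2}-\frac{h''}{h}-\frac{\varepsilon ah'}{rh}\geq\frac{1-c^2-b-\varepsilon a}{h^2}=0 .
\end{gather*}
Shrink this space by a large factor and normalize the density. On the annulus $1/8\leq r\leq1/4$ the result is $C^2$-close to $dr^2+c^2r^2g_{\mathbb{S}^{n-1}}$ with density $r^{\varepsilon a}$, which tends to the flat unweighted annulus as $a\to0$. Using a cutoff function, glue it into $\R^n/\Z^n$ in place of a ball. We obtain weighted manifolds of bounded diameter, with totally geodesic boundary and Bakry--\'Emery tensor $\geq-\eta$, for any $\eta>0$. They are $\rcd(-\eta,n+\varepsilon)$ spaces \cite{han}, and a re-scaling finishes the proof.
\end{proof}

\section{Preliminary material}\label{sec:prelims}

\subsection{Notation} We write $u=v\pm c$ for $\vert u-v\vert\leq c$, and $\mathbf{e}_1,\ldots,\mathbf{e}_k$ for the standard basis of $\R^k$. The symbol $\tau$ stands for a positive quantity that depends only on $k$ and $\delta$ and tends to $0$ as $\delta\to0$. Its value may change from one occurrence to the next.

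\subsection{Alexandrov spaces} Alexandrov spaces are assumed to be complete, connected and finite dimensional, hence proper. They may have boundary. Our reference is \cite{bgp}. We denote by $\Sigma_x$ the space of directions at $x$. For a compact set $A$ not containing $x$, we denote by $A'_x\subset\Sigma_x$ the set of directions of shortest paths from $x$ to $A$. The following inequality is from \cite{ls, sturm}.

\begin{theorem}[Lang--Schroeder, Sturm]\label{thm:lss}
For $\xi_1,\ldots,\xi_m\in\Sigma_x$ and $c_1,\ldots,c_m\geq0$, one has $\sum_{a,b}c_ac_b\cos\angle(\xi_a,\xi_b)\geq0$.
\end{theorem}

A \emph{$(k,\delta)$-strainer of length $\ell$} at $y$ consists of $k$ pairs $(a_j,b_j)$ of points at distance $\geq\ell$ from $y$, such that the comparison angle at $y$ is $>\pi-\delta$ for the two points of a pair and $>\pi/2-\delta$ for points of different pairs. The next result is \cite[Theorem 9.4]{bgp}.

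\begin{theorem}[Burago--Gromov--Perelman]\label{thm:bgp}
Let $Y$ be a $k$-dimensional Alexandrov space of curvature $\geq-1$, and $(a_j,b_j)$ a $(k,\delta)$-strainer of length $\ell\leq1$ at $y$, with $\delta$ small. Then $(d(a_1,\cdot),\ldots,d(a_k,\cdot))$ is a $(1+\tau)$-bi-Lipschitz homeomorphism from $B_{\delta\ell}(y)$ onto an open subset of $\R^k$.
\end{theorem}

\subsection{Regular maps} Let $\Omega$ be an open subset of an Alexandrov space. A function on $\Omega$ is \emph{admissible} if it is presented as a finite sum $g=\sum_a\psi_a(d(A_a,\cdot))$, where the $A_a$ are compact sets disjoint from $\Omega$ and the $\psi_a$ are smooth, increasing and concave. If $\bar g=\sum_b\bar\psi_b(d(B_b,\cdot))$ is another such function, set
\[ \langle g,\bar g\rangle_x:=\sum_{a,b}\psi_a'(d(A_a,x))\,\bar\psi_b'(d(B_b,x))\,\cos\angle\big((A_a)'_x,(B_b)'_x\big), \]
where the angle between two sets of directions is the minimal one. This pairing depends on the presentations, and is bilinear with respect to positive combinations.

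A map $\Pi=(g_1,\ldots,g_m):\Omega\to\R^m$ with admissible components is \emph{regular} if there is $c>0$ such that at each $x\in\Omega$:
\begin{enumerate}[(1)]
\item $\langle g_i,g_j\rangle_x<-c$ for all $i\neq j$.
\item There is $\xi\in\Sigma_x$ along which every $g_i$ has derivative $>c$.
\end{enumerate}
The following is the main theorem of \cite{per94} (see also \cite[Section 6]{kap}).

\begin{theorem}[Perelman]\label{thm:perelman}
Let $\Pi:\Omega\to\R^m$ be regular and $D\subset\R^m$ an open ball. If $\Pi:\Pi^{-1}(D)\to D$ is proper, then it is a locally trivial fibration.
\end{theorem}

\subsection{$\rcd(K,N)$ spaces} An $n$-dimensional Alexandrov space of curvature $\geq-\kappa$, with its Hausdorff measure, is an $\rcd(-(n-1)\kappa,n)$ space \cite{pet, zhang-zhu}. The $\rcd$ condition passes to universal covers \cite{mw}, and we use the usual compactness and stability theorem (see \cite[Section 3]{zz}). By the splitting theorem, an $\rcd(0,N)$ space with co-compact isometry group is a product $\R^m\times Z$ with $Z$ compact, and its isometries respect the product \cite{gigli, mw}. We also need the Margulis Lemma \cite{dszz}.

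\begin{theorem}[Deng--Santos-Rodr\'iguez--Zamora--Zhao]\label{thm:margulis}
For each $N\geq1$ there are $\varepsilon>0$, $C\in\mathbb{N}$ such that the fundamental group of an $\rcd(-\varepsilon,N)$ space of diameter $\leq1$ has a normal nilpotent subgroup of index $\leq C$ whose step and rank are at most $N$.
\end{theorem}

\subsection{Group theory} The following fact is classical. We call an action \emph{co-bounded} if the translates of some ball cover the space.

\begin{lemma}\label{lem:translations}
A co-bounded nilpotent group $G$ of isometries of $\R^m$ consists of translations.
\end{lemma}

\begin{proof}
Let $V$ be the span of the translations in $G$. The linear parts of $G$ act on $V$ unipotently and orthogonally, hence trivially. If $V\neq\R^m$, the group induced by $G$ on $\R^m/V$ has a non-trivial central element. Its displacement function is invariant, hence bounded, so it is a translation. A preimage in $G$ is then a translation outside $V$, which is impossible.
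\end{proof}

\section{Topological Lemma}\label{sec:topology}

Let $X$ be an Alexandrov space, $W\subset X$ a bounded open set, and $A_1,\ldots,A_L$ compact sets disjoint from $\overline W$. Fix constants $r_a$ and set
\[ h_a:=d(A_a,\cdot)-r_a,\hspace{2cm} h:=(h_1,\ldots,h_L). \]
We identify $\R^{kL}$ with the space of $k\times L$ matrices. The next lemma says that the slices $\{Th=c\}$ form a bundle as both $c$ and $T$ vary.

\begin{lemma}\label{lem:slices}
Let $T_0\in\R^{kL}$ be such that $T_0h$ does not vanish on $\partial W$. Assume $(T_0h)_j=g_j^+-g_j^-$ for each $j$, where the $g_j^\pm$ are non-negative linear combinations of the $h_a$ satisfying
\begin{equation}\label{eq:pairings}
 \langle g_j^+,g_j^-\rangle_x\leq-\frac18,\hspace{1.5cm}\langle g_i^\pm,g_j^\pm\rangle_x\leq\frac1{32k}\quad\text{for }i\neq j,
\end{equation}
for all $x\in W$ and all four choices of signs. Then the map
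\[ \Theta:W\times\R^{kL}\to\R^k\times\R^{kL},\hspace{1.5cm}\Theta(x,T):=(Th(x),T), \]
is a trivial fiber bundle over a neighborhood of $(0,T_0)$.
\end{lemma}

\begin{proof}
We work in the Alexandrov space $X\times\R^k\times\R^{kL}$, with coordinates $(x,z,S)$ and $S=(s_{ja})$. Fix $0<s_0<\min_ad(A_a,\overline W)$ and $M>s_0+\sup_W\vert h\vert$. The function $\psi(t):=Mt-t^2/2$ is increasing and concave for $t<M$, and
\begin{equation}\label{eq:polarization}
 \psi(t-s)-\psi(t)=st-Ms-s^2/2 .
\end{equation}
Let $v_0,\ldots,v_k\in\R^k$ and $w_0,\ldots,w_{kL}\in\R^{kL}$ be the vertices of regular simplices centered at the origin, with $\vert v_j\vert^2=1/16$ and $\vert w_l\vert^2=1/(64k)$. For $\sigma\in[0,1]$, $1\leq j\leq k$, and $1\leq l\leq kL$, define
\begin{align*}
 p_j^+&:=g_j^+(x)+\sigma\sum_a\psi(h_a(x)-s_{ja})+\langle v_j,z\rangle+\langle w_0,S\rangle,\\
 p_j^-&:=g_j^-(x)+\sigma\sum_a\psi(h_a(x))+\langle v_j,z\rangle+\langle w_0,S\rangle,\\
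 q_l&:=\langle w_l,S\rangle .
\end{align*}
Since $v_1,\ldots,v_k$ is a basis, the equation $p^-=0$ determines $z$ as a continuous function of $(x,S)$. Choose $z_0$ larger than the norm of this function for all $x\in\overline W$, $\vert S\vert\leq s_0$, $\sigma\in[0,1]$. Set
\[ \Omega:=W\times B_{z_0}(0)\times B_{s_0}(0),\hspace{1.5cm}\Pi:=(p^+,p^-,q):\Omega\to\R^{2k+kL}. \]

We first check that the components of $\Pi$ are admissible. Each of the functions $h_a(x)$, $h_a(x)-s_{ja}$, and each non-zero linear function of $(z,S)$, agrees on $\Omega$ with the distance to a closed set, up to a positive factor and an additive constant. For the first and last kinds, use $A_a\times\R^{k+kL}$ and the product of $X$ with a half-space. For the second kind, use $\{d(A_a,\cdot)\leq s_{ja}\}$. Indeed, if $t:=d(A_a,x)>\vert s_{ja}\vert$, the distance to this set is $(t-s_{ja})/\sqrt2$. The shortest paths to it move $x$ along a shortest path to $A_a$ while increasing $s_{ja}$ at the same rate. Intersecting these closed sets with a large closed ball makes them compact and changes nothing on $\Omega$. So $\Pi$ has admissible components.

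This description of the shortest paths also computes the pairing. Write $\zeta=(z,S)$, and write two of the above functions as $\epsilon h_a+\langle u,\zeta\rangle$ and $\epsilon'h_b+\langle u',\zeta\rangle$ with $\epsilon,\epsilon'\in\{0,1\}$. By the formula for angles in a product, their pairing is
\[ \epsilon\epsilon'\langle h_a,h_b\rangle_x+\langle u,u'\rangle . \]
Hence for $\sigma=0$, by \eqref{eq:pairings}, at every point of $\Omega$ we have
\begin{align*}
 \langle p_j^+,p_j^-\rangle&\leq-\frac18+\frac1{16}+\frac1{64k}<0,\\
 \langle p_i^\pm,p_j^\pm\rangle&\leq\frac1{32k}-\frac1{16k}+\frac1{64k}<0\qquad\text{for }i\neq j,\\
 \langle p_j^\pm,q_l\rangle&=\langle w_0,w_l\rangle<0,\\
 \langle q_l,q_{l'}\rangle&=\langle w_l,w_{l'}\rangle<0\qquad\text{for }l\neq l'.
\end{align*}
Choose $\dot S$ with $\langle w_l,\dot S\rangle>0$ for all $l\geq1$, and then $\dot z$ with $\langle v_j,\dot z\rangle+\langle w_0,\dot S\rangle>0$ for all $j\geq1$. All components of $\Pi$ increase along $(0,\dot z,\dot S)$. The terms containing $\sigma$ change these pairings and derivatives by $O(\sigma)$, uniformly on $\Omega$. We can therefore fix $\sigma>0$ for which $\Pi$ is regular.

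Put $T:=T_0+\sigma S$. By \eqref{eq:polarization},
\begin{equation}\label{eq:difference}
 p_j^+-p_j^-=(Th(x))_j-\sigma\sum_a\big(Ms_{ja}+s_{ja}^2/2\big).
\end{equation}
If $\Pi$ vanishes at a point of the compact set $\overline\Omega$, then $S=0$, $T_0h(x)=0$, and $\vert z\vert<z_0$, so the point lies in $\Omega$. Thus some ball $D$ around $0$ misses $\Pi(\partial\Omega)$, and $\Pi$ is proper over $D$. By Theorem \ref{thm:perelman}, after shrinking $D$, the map $\Pi$ is a trivial bundle over $D$.

Finally, restrict this bundle to $D\cap\{p^-=0\}$. The map $(x,z,S)\mapsto(x,T)$ identifies $\Omega\cap\{p^-=0\}$ with $W\times B_{\sigma s_0}(T_0)$. By \eqref{eq:difference}, under this identification $(p^+,q)$ equals $\Theta$ followed by a homeomorphism of $\R^k\times\R^{kL}$ that sends $(0,T_0)$ to $0$. The result follows.
\end{proof}

\section{Fibration Theorem}\label{sec:fibration}

We prove a statement that contains Theorem \ref{thm:fibration} and is also suited to Theorem \ref{thm:infranil}.

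\begin{definition}\label{def:submetry}
A map $\varphi:X\to Y$, not necessarily continuous, is a \emph{$\delta$-submetry} if preimages of bounded sets are bounded and:
\begin{enumerate}[(1)]
\item If $d(x,x')\leq1/\delta$, then $d(\varphi(x),\varphi(x'))\leq d(x,x')+\delta$.
\item If $d(\varphi(x),y)\leq1/\delta$, then there is $x'\in X$ with $d(\varphi(x'),y)\leq\delta$ and $d(x,x')\leq d(\varphi(x),y)+\delta$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:equivariant}
For each $k\geq1$ there is $\delta_0>0$ such that the following holds for $\delta\leq\delta_0$. Let $X$, $Y$ be Alexandrov spaces of curvature $\geq-\delta^2$. Assume $\dim Y=k$ and each ball $B_{1/\delta}(y)\subset Y$ is $\delta$-close to $B_{1/\delta}(0)\subset\R^k$ in the pointed Gromov--Hausdorff sense. Let $\Gamma$ be a discrete group acting by isometries on $X$ and $Y$, properly on $Y$, and let $\varphi:X\to Y$ be an equivariant $\delta$-submetry.

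Then there is an equivariant locally trivial fibration $f:X\to Y$ at uniform distance $\leq\tau$ from $\varphi$ such that:
\begin{enumerate}[(i)]
\item $B_{(1-\tau)r}(f(x))\subset f(B_r(x))\subset B_{(1+\tau)r}(f(x))$ for all $x\in X$, $r>0$.
\item For each unit speed minimizing geodesic $c:[0,l]\to X$ with $l\leq1$, the ratio $d(f(c(0)),f(c(t)))/t$ varies by at most $\tau$ on $(0,l]$.
\end{enumerate}
\end{theorem}

In this section $C$ denotes constants depending only on $k$. Set $R:=\delta^{-1/2}$. For $a\in Y$, let $A_a$ be the closure of $\{x\in X\mid d(\varphi(x),a)\leq\delta\}$. It is a non-empty compact set. Define
\[ u_a:=d(a,\cdot):Y\to\R,\hspace{2cm}\tilde u_a:=d(A_a,\cdot):X\to\R . \]

Fix $o\in Y$ and a Gromov--Hausdorff approximation $\iota$ from $B_{1/\delta}(o)$ to the Euclidean ball with $\iota(o)=0$. We call $a\in Y$ a \emph{reference point} for $o$ if $d(a,o)=R\pm20$, and set $e_a:=-\iota(a)/\vert\iota(a)\vert$. These vectors are $\tau$-dense in the unit sphere. Let $X_o:=\varphi^{-1}(B_{10}(o))$. For reference points $a,b$, Definition \ref{def:submetry} gives
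\begin{equation}\label{eq:lift}
 \tilde u_a=u_a\circ\varphi\pm2\delta\ \text{ on }X_o,\hspace{1.5cm}d(A_a,A_b)\geq d(a,b)-3\delta .
\end{equation}

\begin{lemma}\label{lem:linear}
Let $x,x'\in X_o$ with $0<d(x,x')\leq20$.
\begin{enumerate}[(1)]
\item $\langle\tilde u_a,\tilde u_b\rangle_x\leq\langle e_a,e_b\rangle+\tau$ for all reference points $a,b$.
\item There is $w=w(x,x')\in\R^k$ with $\vert w\vert\leq1$ such that for all reference points $a$,
\[ D_a:=\frac{\tilde u_a(x')-\tilde u_a(x)}{d(x,x')}=\langle e_a,w\rangle\pm\tau . \]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:lift}, shortest paths from $x$ to $A_a$ and $A_b$ have length $R\pm C$, and their endpoints are at distance $\geq R\vert e_a-e_b\vert-C$. As the curvature is $\geq-R^{-4}$, angle comparison gives (1).

Let $\xi\in\Sigma_x$ point to $x'$ and choose $\xi_a\in(A_a)'_x$. Along the geodesic from $x$ to $x'$ one has $\tilde u_a''\leq C/R$ in the barrier sense, so
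\[ D_a\leq-\cos\angle(\xi,\xi_a)+\tau. \]
Take finitely many weights $c_a\geq0$ with sum $1$, and let $m:=-\sum c_a\cos\angle(\xi,\xi_a)$. If $m>0$, apply Theorem \ref{thm:lss} to the directions $\xi_a$ with weights $c_a$ and $\xi$ with weight $m$. By (1), this gives $m^2\leq\vert\sum c_ae_a\vert^2+\tau$. So in all cases
\[ \sum c_aD_a\leq\Big\vert\sum c_ae_a\Big\vert+\tau . \]
By the minimax theorem and compactness of the unit ball, there is $w$ with $\vert w\vert\leq1$ and $D_a\leq\langle e_a,w\rangle+\tau$ for all $a$. Exchanging $x$ and $x'$, we get $w'$ with $-D_a\leq\langle e_a,w'\rangle+\tau$ for all $a$. Adding these inequalities and using the density of the $e_a$ gives $\vert w+w'\vert\leq\tau$, which proves (2).
\end{proof}

Choose reference points $b_j$ with $e_{b_j}=\mathbf{e}_j\pm\tau$, and define $z:B_{10}(o)\to\R^k$ by $z_j:=u_{b_j}-u_{b_j}(o)$. By Theorem \ref{thm:bgp} applied at scale $R$, this is a $(1+\tau)$-bi-Lipschitz homeomorphism onto an open set. Its image therefore contains $B_9(0)$. The proof of Lemma \ref{lem:linear} also applies to the functions $u_a$ on $Y$, and yields
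\begin{equation}\label{eq:linear-y}
 u_a(y')-u_a(y)=\langle e_a,z(y')-z(y)\rangle\pm\tau\,d(y,y')\quad\text{for }y,y'\in B_{10}(o).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:equivariant}]
\emph{Step 1: invariant weights} (cf.\ \cite[Lemma 4.1]{zz}). Let $\mathcal P\subset Y$ be a set of representatives of a maximal family of orbits at mutual distance $\geq1$. For each $p\in\mathcal P$ choose $a_1(p),\ldots,a_k(p)\in Y$ at distance $R\pm1$ from $p$ and $\sqrt2R\pm1$ from each other. For $\alpha=(\gamma,p,j)$ in the index set $I:=\Gamma\times\mathcal P\times\{1,\ldots,k\}$, put
\[ c_\alpha:=\gamma p,\qquad a_\alpha:=\gamma a_j(p),\qquad m_\alpha:=1/\#\{\gamma'\in\Gamma\mid d(\gamma'p,p)\leq1\}. \]
The indices with $c_\alpha$ in a given set of diameter $<1$ have total mass $\sum m_\alpha\leq k$. Those with $c_\alpha$ in a given closed ball of radius $2$ have total mass $\geq k$. Hence the functions
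\[ \theta_\alpha(y):=m_\alpha^{1/2}\max\{0,3-d(y,c_\alpha)\} \]
define a $C$-Lipschitz map $\theta:Y\to\ell^2(I)$ with $\vert\theta\vert^2\geq k$. Set $\chi:=\sqrt k\,\theta/\vert\theta\vert$, which is also $C$-Lipschitz. Let $Q(y)$ be the symmetric operator on $\ell^2(I)$ with matrix
\[ Q_{\alpha\beta}(y):=\chi_\alpha(y)\chi_\beta(y)\Big(1-\frac{d(a_\alpha,a_\beta)^2}{2R^2}\Big). \]

Fix $o\in Y$. On $B_5(o)$ only the finitely many indices in $I_o:=\{\alpha\mid c_\alpha\in B_8(o)\}$ contribute, and the corresponding $a_\alpha$ are reference points for $o$. We write $e_\alpha$, $u_\alpha$, $\tilde u_\alpha$ for the objects attached to $a_\alpha$. For $y\in B_5(o)$ define
\[ E(y):\R^k\to\ell^2(I),\hspace{1.5cm}E(y)w:=(\chi_\alpha(y)\langle e_\alpha,w\rangle)_\alpha . \]
For fixed $(\gamma,p)$ the $k$ vectors $e_\alpha$ are $\tau$-close to an orthonormal basis. Since $\vert\chi\vert^2=k$, in operator norm we get $E^\ast E=\Id\pm\tau$ and $Q=EE^\ast\pm\tau$. So $Q(y)$ has $k$ eigenvalues near $1$ and the others near $0$. Let $P(y)$ be its spectral projection for the eigenvalues $>1/2$. Then $P=EE^\ast\pm\tau$, and $P$ is $C$-Lipschitz in $y$ by the contour integral formula. Note that $P$ does not depend on $o$.

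\emph{Step 2: the map.} We claim that for each $x\in X$ there is exactly one $y$ with $d(y,\varphi(x))\leq1$ and
\begin{equation}\label{eq:def-f}
 P(y)\big(\chi_\alpha(y)(\tilde u_\alpha(x)-u_\alpha(y))\big)_\alpha=0 .
\end{equation}
We then set $f(x):=y$. All the data are $\Gamma$-invariant, so $f$ is equivariant.

Assume $\varphi(x)\in B_3(o)$, and write $u=(u_\alpha)_{\alpha\in I_o}$, $\tilde u=(\tilde u_\alpha)_{\alpha\in I_o}$. Consider
\[ T(y):=E(y)^\ast P(y)\,\mathrm{diag}(\chi(y)):\ell^\infty(I_o)\to\R^k . \]
Regardless of the size of $I_o$, for $y,y'\in B_5(o)$ and $w\in\R^k$ we have
\begin{equation}\label{eq:T}
\begin{gathered}
 \Vert T(y)\Vert\leq C,\hspace{1.5cm}\Vert T(y)-T(y')\Vert\leq C\,d(y,y'),\\
 T(y)(\langle e_\alpha,w\rangle)_\alpha=w\pm\tau\vert w\vert .
\end{gathered}
\end{equation}
As $E(y)^\ast$ is injective on the image of $P(y)$, equation \eqref{eq:def-f} is equivalent to
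\begin{equation}\label{eq:local-f}
 G_x(y):=T(y)(\tilde u(x)-u(y))=0 .
\end{equation}
By \eqref{eq:lift}, \eqref{eq:linear-y} and \eqref{eq:T}, we have $G_x(y)=z(\varphi(x))-z(y)\pm\tau_1$ for some fixed value $\tau_1$ of $\tau$. Let $B$ be the closed ball of radius $\tau_1$ around $z(\varphi(x))$. Then every solution satisfies $z(y)\in B$, and the map $z(y)\mapsto z(y)+G_x(y)$ sends $B$ to itself. If $z(y),z(y')\in B$, then $\Vert\tilde u(x)-u(y')\Vert_\infty\leq\tau$, so
\begin{align*}
 G_x(y')-G_x(y)&=-T(y)(u(y')-u(y))+(T(y')-T(y))(\tilde u(x)-u(y'))\\
 &=-(z(y')-z(y))\pm\tau\,d(y,y') .
\end{align*}
Thus this map is a contraction. This proves the claim and shows that $d(f,\varphi)\leq\tau$.

\emph{Step 3: metric properties.} Let $0<d(x,x')\leq1$, $y:=f(x)$, $y':=f(x')$, and take $o=y$. Subtracting the equations \eqref{eq:local-f} for $x$ and $x'$,
\[ T(y)(u(y')-u(y))=T(y)(\tilde u(x')-\tilde u(x))+(T(y')-T(y))(\tilde u(x')-u(y')). \]
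The last term has norm $\leq\tau\,d(y,y')$. By Lemma \ref{lem:linear}, \eqref{eq:linear-y} and \eqref{eq:T}, we obtain
\begin{equation}\label{eq:differential}
 \frac{z(f(x'))-z(f(x))}{d(x,x')}=w(x,x')\pm\tau .
\end{equation}
In particular $f$ is $(1+\tau)$-Lipschitz. If $x''$ lies on a geodesic from $x$ to $x'$, the bound $\tilde u_a''\leq C/R$ gives $\langle e_a,w(x,x'')-w(x,x')\rangle\geq-\tau$ for all $a$. So $w(x,x'')=w(x,x')\pm\tau$, and (ii) follows.

Now let $y_1\neq f(x)$, and let $y_2$ lie on a geodesic from $f(x)$ to $y_1$, at small distance $t$ from $f(x)$. Choose a reference point $b$ with $e_b=-z(y_2)/t\pm\tau$, and let $x'$ be at distance $t$ from $x$ on a shortest path to $A_b$. Then $D_b=-1$, which forces $w(x,x')=-e_b\pm\tau$. By \eqref{eq:differential}, $d(f(x'),y_2)\leq\tau t$. So for a fixed value $\tau_2$ of $\tau$,
\[ d(f(x'),y_1)\leq d(f(x),y_1)-(1-\tau_2)\,d(x,x'). \]
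It follows that for any $x_0\in X$, the proper function $d(f(\cdot),y_1)+(1-2\tau_2)\,d(x_0,\cdot)$ attains its minimum in $f^{-1}(y_1)$. Comparing with its value at $x_0$ completes the proof of (i).

\emph{Step 4: local triviality.} Fix $o\in Y$ and let $W:=f^{-1}(B_{1/2}(o))$, a bounded open set. For each reference point $a$ put $h_a:=\tilde u_a-u_a(o)$, and let $T_0:=T(o)$. By Step 2, for $x\in\overline W$ and $y\in B_{1/4}(o)$,
\begin{equation}\label{eq:fiber}
 f(x)=y\quad\Longleftrightarrow\quad T(y)h(x)=T(y)(u(y)-u(o)).
\end{equation}
In particular $T_0h$ does not vanish on $\partial W$.

Split the $j$-th row of $T_0$ into its positive and negative parts $t_{j\alpha}^\pm\geq0$. By \eqref{eq:T},
\[ \sum_\alpha t_{j\alpha}^\pm\leq C,\hspace{1.5cm}\sum_\alpha(t_{j\alpha}^+-t_{j\alpha}^-)e_\alpha=\mathbf{e}_j\pm\tau. \]
Choose $\lambda_j\in[0,C]$ and a reference point $b(j)$ such that $\sum_\alpha t^-_{j\alpha}e_\alpha+\lambda_je_{b(j)}$ is $\tau$-close to $-\mathbf{e}_j/2$. Then $\sum_\alpha t^+_{j\alpha}e_\alpha+\lambda_je_{b(j)}$ is $\tau$-close to $\mathbf{e}_j/2$. Set
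\[ g_j^\pm:=\sum_\alpha t^\pm_{j\alpha}h_\alpha+\lambda_jh_{b(j)} . \]
We have $g_j^+-g_j^-=(T_0h)_j$, and Lemma \ref{lem:linear}(1) gives, on $W$,
\[ \langle g_j^+,g_j^-\rangle\leq-\tfrac14+\tau,\hspace{1.5cm}\langle g_i^\pm,g_j^\pm\rangle\leq\tau\quad\text{for }i\neq j. \]
Append the functions $h_{b(j)}$ to $h$, and zero columns to the matrices $T(y)$. If $\delta_0$ is small enough, Lemma \ref{lem:slices} applies. By \eqref{eq:fiber}, over $B_{1/4}(o)$ the map $x\mapsto(x,f(x))$ identifies $f$ with the pullback of $\Theta$ along the continuous map
\[ y\mapsto\big(T(y)(u(y)-u(o)),\,T(y)\big). \]
This map sends $o$ to $(0,T_0)$, so $f$ is trivial over a neighborhood of $o$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fibration}]
Multiply all distances by $\delta/\varepsilon$. The curvatures become $\geq-\delta^2$, the strainers have length $\geq1/\delta$, and $\varphi$ is a $2\delta$-submetry. Any pointed limit of such spaces $Y$ as $\delta\to0$ is non-negatively curved, has dimension $\leq k$, and contains $k$ orthogonal lines, so it is $\R^k$. Hence Theorem \ref{thm:equivariant} applies with trivial $\Gamma$ and with $\delta$ replaced by some $\tau$. We get a fibration $f$ with $d(f,\varphi)\leq\tau\leq1$, and it remains to check \eqref{eq:als}.

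Let $c$ be a unit speed minimizing geodesic from $x$ to $x'$, and $s$ the ratio in \eqref{eq:als}. Since $f$ changes distances by at most $\tau$, its fibers have diameter $\leq\tau$, and the ratio is $1\pm\tau$ for points at distance $\geq1$. Together with Theorem \ref{thm:equivariant}(ii), this gives $d(f(x),f(c(t)))=(s\pm\tau)t$ for small $t$.

Let $c'$ be a geodesic from $x$ to another point of its fiber, making an angle $\beta<\pi/2$ with $c$. By (ii), $d(f(x),f(c'(t)))\leq\tau t$. Since $d(c(t),c'(t\cos\beta))=t\sin\beta+o(t)$, property (i) gives $s\leq\sin\beta+\tau$. Also $s\leq1+\tau$, so $s\leq\sin\theta+\tau$.

Conversely, by (i) the fiber through $x$ contains points $x_t$ with $d(x_t,c(t))\leq(s+\tau)t$. If $s+\tau<1$, passing to the tangent cone at $x$ shows that the angles $\angle x'xx_t$ have upper limit $\leq\arcsin(s+\tau)$ as $t\to0$. So in all cases $\sin\theta\leq s+\tau$.
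\end{proof}

\section{Maps to infranilmanifolds}\label{sec:infranil}

As in \cite{zz, wang}, we compare a cover of $X$ equivariantly with a nilpotent Lie group. For manifolds and abelian groups, the passage from an equivariant almost submetry to a fibration appears in \cite{hhwz}. Here that step is supplied by Theorem \ref{thm:equivariant}.

\begin{proof}[Proof of Theorem \ref{thm:infranil}]
Suppose the statement fails for $\rcd(-1/i,N)$ spaces $X_i$ and morphisms $\rho_i:\Gamma_i:=\pi_1(X_i)\to\Lambda_i$. Limits and the phrase ``for large $i$'' refer to a fixed non-principal ultrafilter. Choose points $p_i$ in the universal covers $\tilde X_i$, write $\vert\gamma\vert:=d(\gamma p_i,p_i)$, and let $\Gamma_i'\trianglelefteq\Gamma_i$ be the subgroups of index $\leq C$ given by Theorem \ref{thm:margulis}.

Since $\Gamma_i$ is generated by elements with $\vert\gamma\vert\leq3$, each coset of $\Gamma_i'$ contains an element with $\vert\gamma\vert\leq3C$. So $\Gamma_i'p_i$ is $(3C+1)$-dense. Consequently, in any subgroup containing $\Gamma_i'$, each $\gamma$ is a product of at most $\vert\gamma\vert+1$ elements of length $\leq D:=6C+3$.

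Let $G$ be the group of sequences $(\gamma_i)$ with $\gamma_i\in\Gamma_i$ and $\vert\gamma_i\vert$ bounded, identifying sequences that agree for large $i$. Define $G'$ in the same way from the groups $\Gamma_i'$. It is a normal nilpotent subgroup of index $\leq C$, and it acts co-boundedly on the limit of $(\tilde X_i,p_i)$. Hence this limit is $\R^m\times Z$ with $Z$ compact. The group $G$ acts on the factor $\R^m$, and by Lemma \ref{lem:translations} each $\gamma\in G'$ acts there as the translation by a vector $t(\gamma)$.

\emph{Step 1: the Lie groups.} Let $L_i$ be the simply connected nilpotent Lie group containing $\Lambda_i':=\rho_i(\Gamma_i')$ as a lattice, and $\mathfrak l_i$ its Lie algebra. Its dimension $k\leq N$ is constant for large $i$. If $k=0$ then $\Lambda_i$ is trivial, and there is nothing to prove. Let $H_i:=\rho_i^{-1}(\Lambda_i')$, and let $H\leq G$ be the corresponding group of sequences. Define $B_i\subset\mathfrak l_i$ as the convex hull of the finite symmetric set
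\[ \{\log\rho_i(\gamma)\mid\gamma\in H_i,\ \vert\gamma\vert\leq D\} \]
together with all iterated brackets of its elements. Then $B_i$ is a symmetric convex body and $[B_i,B_i]\subset B_i$. Identify $\mathfrak l_i$ with $\R^k$ so that the John ellipsoid of $B_i$ is the unit ball, and use exponential coordinates on $L_i$. The structure constants are bounded, so the group laws converge to that of a simply connected nilpotent Lie group $L$.

By the factorization above, the $\rho_i$ converge to a morphism $\rho:H\to L$, and $\rho(\gamma)$ is bounded in terms of $\lim\vert\gamma_i\vert$. For $\gamma\in G'$ we have $\lim\vert\gamma_i\vert\leq\vert t(\gamma)\vert+\diam(Z)$. Since $L$ has no non-trivial bounded subgroups, $\rho\vert_{G'}$ factors through $t$. So $\rho(G')$ is abelian, and $\log\rho(\gamma)$ is an additive function of $t(\gamma)$ that is bounded on bounded sets. Such a function is continuous, so it extends to the closure of $t(G')$, and then to a linear map $\pi:\R^m\to\R^k$.

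The image of $\pi$ is an abelian subalgebra. It contains $\log\rho(H)$, because each element of $H$ has a non-zero power in $G'$. It therefore contains the limit of the bodies $B_i$. We conclude that $\pi$ is onto and $L=\R^k$ is abelian.

\emph{Step 2: the holonomy.} The conjugation action of $\Lambda_i$ on $\Lambda_i'$ extends to $L_i$. The group
\[ \hat L_i:=(L_i\rtimes\Lambda_i)/\{(\lambda^{-1},\lambda)\mid\lambda\in\Lambda_i'\} \]
contains $\Lambda_i$ as a co-compact lattice. The quotient $\Phi:=\hat L_i/L_i=\Lambda_i/\Lambda_i'$ has order $\leq C$, so it is independent of $i$ for large $i$. For $(\gamma_i)\in G$, the automorphisms $\Ad\rho_i(\gamma_i)$ of $\mathfrak l_i$ are uniformly bounded, since they are so on the generators of $B_i$ and hence on their brackets.

Choose sections $s_i:\Phi\to\hat L_i$ whose values are images of elements of length $\leq3C$. The defects
\[ c_i(\phi,\phi'):=s_i(\phi)s_i(\phi')s_i(\phi\phi')^{-1}\in L_i \]
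are uniformly bounded. Replace $s_i(\phi)$ by $\exp(-b_i(\phi))s_i(\phi)$, where $b_i(\phi)$ is the average of $\log c_i(\phi,\phi')$ over $\phi'$. By the cocycle identity, the new defects lie one step deeper in the lower central series of $L_i$, and they are still bounded. After at most $N$ such corrections, $s_i$ is a morphism.

Thus $\hat L_i=L_i\rtimes s_i(\Phi)$ acts on $L_i$ by affine maps. For $\gamma\in G$, the $L_i$-components of $\rho_i(\gamma_i)$ are bounded, and so are the automorphisms $\Ad s_i(\phi)$. In the limit we get an affine action of $G$ on $\R^k$, in which $\gamma\in G'$ acts as the translation by $\pi(t(\gamma))$.

\emph{Step 3: the almost submetry.} For $g\in G$, the affine map $g\circ\pi\circ g^{-1}$ depends only on the class of $g$ in $G/G'$. It is $G'$-equivariant, so its linear part is $\pi$. Averaging over $G/G'$ gives a $G$-equivariant affine surjection $\R^m\to\R^k$. Equip $\R^k$ with the quotient inner product. Then $G$ acts on $\R^k$ by isometries, and we have an equivariant submetry $\varphi:\R^m\times Z\to\R^k$.

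Average this inner product over $\Ad s_i(\Phi)$, and let $Y_i$ be $L_i$ with the resulting left invariant metric. The averaged inner products converge to the original one. So the homogeneous manifolds $Y_i$ converge smoothly to the flat space $\R^k$. The group $\Lambda_i$ acts on $Y_i$ isometrically, properly and co-compactly. It acts freely because it is torsion-free, so $Y_i/\Lambda_i$ is an infranilmanifold.

Choose representatives of the $\Gamma_i$-orbits in the closed unit ball around $p_i$. On them, define $\varphi_i$ by composing $\varphi$ with Gromov--Hausdorff approximations realizing the convergence $\tilde X_i\to\R^m\times Z$. Extend it to a $\rho_i$-equivariant map $\varphi_i:\tilde X_i\to Y_i$. Since $\varphi$ is $G$-equivariant, $\varphi_i(x_i)\to\varphi(x)$ whenever $x_i\to x$.

Multiply all distances by a fixed factor so that $\tilde X_i$ has curvature $\geq-\delta_0^2$, with $\delta_0$ as in Theorem \ref{thm:equivariant}. By equivariance, conditions (1) and (2) of Definition \ref{def:submetry} need only be checked for $x$ at bounded distance from $p_i$. As $\varphi$ is a submetry, they hold with $\delta=\delta_0$ for large $i$. They pass to the induced map $\tilde X_i/\ker\rho_i\to Y_i$, under which bounded sets have bounded preimages because $\Lambda_i$ acts properly on $Y_i$.

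Theorem \ref{thm:equivariant} now gives a $\Lambda_i$-equivariant locally trivial fibration $\tilde X_i/\ker\rho_i\to Y_i$. It descends to a locally trivial fibration $X_i\to Y_i/\Lambda_i$ inducing $\rho_i$, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ranks}]
For (i), take $\Lambda$ to be $H_1(X)$ modulo torsion. For (ii), take $\Lambda=\pi_1(X)$. For (iii), pass to the cover given by Theorem \ref{thm:margulis}, whose diameter is bounded in terms of $N$. Re-scale it, and take $\Lambda$ to be the quotient of its nilpotent fundamental group by the finite torsion subgroup. In each case the base is aspherical. By the long exact homotopy sequence, the fiber is connected and its fundamental group is the kernel of the morphism to $\Lambda$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{anderson} M. Anderson, \emph{Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem}, Duke Math. J. 68 (1992).

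\bibitem{bgp} Yu. Burago, M. Gromov, G. Perelman, \emph{A. D. Alexandrov spaces with curvature bounded below}, Russian Math. Surveys 47 (1992).

\bibitem{dszz} Q. Deng, J. Santos-Rodr\'iguez, S. Zamora, X. Zhao, \emph{Margulis Lemma on $\rcd(K,N)$ spaces}, arXiv:2308.15215.

\bibitem{fuj1} T. Fujioka, \emph{A fibration theorem for collapsing sequences of Alexandrov spaces}, J. Topol. Anal. 15 (2023).

\bibitem{fuj2} T. Fujioka, \emph{Collapsing to Alexandrov spaces with isolated mild singularities}, Differential Geom. Appl. 86 (2023).

\bibitem{fukaya} K. Fukaya, \emph{Collapsing Riemannian manifolds to ones of lower dimensions}, J. Differential Geom. 25 (1987).

\bibitem{gigli} N. Gigli, \emph{The splitting theorem in non-smooth context}, arXiv:1302.5555.

\bibitem{han} B.-X. Han, \emph{Measure rigidity of synthetic lower Ricci curvature bound on Riemannian manifolds}, Adv. Math. 373 (2020).

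\bibitem{hhwz} H. Huang, X.-T. Huang, J. Wang, X. Zhu, \emph{Fibrations, the first Betti number, and almost nonnegative Ricci curvature}, arXiv:2605.24380.

\bibitem{hnw} E. Hupp, A. Naber, K.-H. Wang, \emph{Lower Ricci curvature and nonexistence of manifold structure}, Geom. Topol. 29 (2025).

\bibitem{kap} V. Kapovitch, \emph{Perelman's stability theorem}, Surveys in Differential Geometry XI (2007).

\bibitem{kpt} V. Kapovitch, A. Petrunin, W. Tuschmann, \emph{Nilpotency, almost nonnegative curvature, and the gradient flow on Alexandrov spaces}, Ann. of Math. 171 (2010).

\bibitem{ls} U. Lang, V. Schroeder, \emph{Kirszbraun's theorem and metric spaces of bounded curvature}, Geom. Funct. Anal. 7 (1997).

\bibitem{mw} A. Mondino, G. Wei, \emph{On the universal cover and the fundamental group of an $\rcd^\ast(K,N)$-space}, J. Reine Angew. Math. 753 (2019).

\bibitem{per94} G. Perelman, \emph{Elements of Morse theory on Aleksandrov spaces}, St. Petersburg Math. J. 5 (1994).

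\bibitem{per97} G. Perelman, \emph{Collapsing with no proper extremal subsets}, Comparison Geometry, MSRI Publ. 30 (1997).

\bibitem{pet} A. Petrunin, \emph{Alexandrov meets Lott--Villani--Sturm}, M\"unster J. Math. 4 (2011).

\bibitem{rt} P. Reiser, F. Tripaldi, \emph{Surgery and positive Bakry--\'Emery Ricci curvature}, arXiv:2410.18859.

\bibitem{rong-xu} X. Rong, S. Xu, \emph{Stability of $e^\epsilon$-Lipschitz and co-Lipschitz maps in Gromov--Hausdorff topology}, Adv. Math. 231 (2012).

\bibitem{sturm} K.-T. Sturm, \emph{Metric spaces of lower bounded curvature}, Exposition. Math. 17 (1999).

\bibitem{wang} J. Wang, \emph{Fibrations and nilpotent collapsing structure}, arXiv:2611.23726.

\bibitem{xu-yao} S. Xu, X. Yao, \emph{Margulis lemma and Hurewicz fibration theorem on Alexandrov spaces}, Commun. Contemp. Math. 24 (2022).

\bibitem{yam91} T. Yamaguchi, \emph{Collapsing and pinching under a lower curvature bound}, Ann. of Math. 133 (1991).

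\bibitem{yam96} T. Yamaguchi, \emph{A convergence theorem in the geometry of Alexandrov spaces}, S\'emin. Congr. 1, Soc. Math. France (1996).

\bibitem{zz} S. Zamora, X. Zhu, \emph{Topological rigidity of small $\rcd(K,N)$ spaces with maximal rank}, arXiv preprint (2024).

\bibitem{zhang-zhu} H.-C. Zhang, X.-P. Zhu, \emph{Ricci curvature on Alexandrov spaces and rigidity theorems}, Comm. Anal. Geom. 18 (2010).

\bibitem{zhou} S. Zhou, \emph{Examples of Ricci limit spaces with infinite holes}, arXiv:2404.00619.

\end{thebibliography}

\end{document}
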